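\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{prob}{Semilinear Calder\'on Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\GD}{\Gamma_D}
\newcommand{\GN}{\Gamma_N}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[The anisotropic Calder\'on problem for semilinear equations]{Equimeasurability, harmonic embeddings, and the anisotropic Calder\'on problem for semilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the anisotropic Calder\'on problem for the equation $\Delta_g u=|u|^{r-1}u$, where $r>0$ is not an odd integer. Adapting a binomial expansion that Fu, Guo and Li used for contractive projections, we first show that the boundary data determine the joint distribution of harmonic functions. Together with Runge approximation, this determines an arbitrary compact manifold with a Lipschitz metric up to isometry, in every dimension $n\geq 2$. The Dirichlet and Neumann data may be confined to arbitrary open sets. Unless $r$ is the Yamabe exponent, these sets may be disjoint, in which case the corresponding linear statement is false. We also show that finitely many boundary patterns suffice for a smooth metric when $n\geq3$, and we solve the anisotropic inverse problem for the porous medium equation $\partial_tu=\Delta_gu^m$ for every $m>1$.
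\end{abstract}
\maketitle

\section{Introduction}

\subsection{A Brief Account of the Anisotropic Calder\'on Problem}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq2$ with nonempty boundary. For $r>0$ put $F(s)=|s|^{r-1}s$, with $F(0)=0$, and consider
\begin{equation}\label{eq:main}
\Delta_gu=F(u)\ \text{ in } M,\qquad u=f\ \text{ on }\partial M.
\end{equation}
If $u_f$ is the solution, the boundary measurements are the numbers
\[
\Lambda(f,h)=\int_{\partial M}h\,\partial_\nu u_f\,dS_g,\qquad f\in C_c^\infty(\GD),\quad h\in C_c^\infty(\GN).
\]
Here $\GD$ and $\GN$ are nonempty open subsets of $\partial M$, on which the voltage is applied and the current is measured. For the equation $\Delta_gu=0$, recovering $g$ from these numbers is the anisotropic form of Calder\'on's problem \cite{Ca,LeU}. We are concerned with its nonlinear counterpart.

\begin{prob}
Do the boundary measurements for \eqref{eq:main} determine $(M,g)$ up to isometry, with no assumption on the geometry of $M$?
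\end{prob}

The following works, on linear and nonlinear equations, form the background of this question.
\begin{itemize}
\item Linear equations, isotropic conductivities in $\R^n$, $n\geq3$: J. Sylvester and G. Uhlmann \cite{SU}.
\item Linear equations, surfaces and real-analytic manifolds: J. Lee and G. Uhlmann \cite{LeU}, M. Lassas and G. Uhlmann \cite{LaU}.
\item Linear equations, a known conformal class with a product structure: D. Dos Santos Ferreira, C. Kenig, M. Salo and G. Uhlmann \cite{DKSU}.
\item Linear equations, non-uniqueness for disjoint $\GD$ and $\GN$: T. Daud\'e, N. Kamran and F. Nicoleau \cite{DKN}.
\item Integer powers, on surfaces or on known manifolds with a product structure: A. Feizmohammadi and L. Oksanen \cite{FO}, M. Lassas, T. Liimatainen, Y.-H. Lin and M. Salo \cite{LLLS}. For partial data in $\R^n$ see \cite{KU,LLLS2}.
\item Non-integer powers, in Euclidean domains or on known manifolds with a product structure: T. Liimatainen, Y.-H. Lin, M. Salo and T. Tyni \cite{LLST}.
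\item The porous medium equation with isotropic coefficients: C. C\^arstea, T. Ghosh, G. Nakamura and G. Uhlmann \cite{CGN,CGU}.
\end{itemize}

The geometric restrictions in the nonlinear results come from the need for complex geometrical optics solutions. Two papers that treat more general geometries are closest to ours. C\^arstea, Feizmohammadi and Oksanen \cite{CFO} obtained results on lower order coefficients of certain semilinear equations on a given general manifold. Lassas, Liimatainen and Salo \cite{LLS} embedded a manifold into the distributions on its boundary by means of harmonic functions, and showed how to recover the metric once two such embeddings have the same image. They obtained the equality of the images in the real-analytic case.

As far as we know, the problem above has remained open for general manifolds of dimension $n\geq3$. We solve it for every $r$ that is not an odd integer. We do not attempt to survey the latest work on the linear problem for smooth metrics. Nothing below depends on it, and the linear analogue of our main theorem is false.

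\subsection{Binomial expansions and the Plotkin--Rudin theorem}

Our method comes from the isometric theory of $L^p$ spaces, and in particular from the circle of ideas around the following theorem \cite{Pl,Ru}.

\begin{thmA}[Plotkin, Rudin]
Suppose that $0<p<\infty$ is not an even integer. For $j=1,2$, let $\mu_j$ be a finite positive measure and let $\phi_j\in L^p(\mu_j;\mathbb C^d)$. If
\[
\int|1+w\cdot\phi_1|^p\,d\mu_1=\int|1+w\cdot\phi_2|^p\,d\mu_2\qquad\text{for all }w\in\mathbb C^d,
\]
then $\phi_1$ and $\phi_2$ have the same distribution.
\end{thmA}

Markovic \cite{Ma} used this theorem to recover a Riemann surface from the $L^1$ norm on its quadratic differentials. Our starting point is a recent result of X. Fu, K. Guo and D. Li \cite{FGL}, which rests on the first variation of the norm.

\begin{thmB}[Fu, Guo, Li]
Let $0<p<1$, and let $P$ be a contractive projection on a closed subspace of a probability $L^p$ space, with $P\mathbf 1=\mathbf 1$. Then there is a conditional expectation that agrees with $P$ at every bounded $f$ for which $Pf$ is bounded.
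\end{thmB}

In their proof, the first variation of the norm at $\mathbf 1+\sum w_jg_j$, in a fixed direction, is expanded in powers of $w$ and $\ol w$. No binomial coefficient vanishes. Hence all moments of a certain pushforward measure are zero, and so is the measure.

We apply this argument to boundary measurements. The leading nonlinear term of $\Lambda(f,h)$ is, up to a constant, the first variation of $\int|v|^{r+1}$ at the harmonic extension of $f$, in the direction of the harmonic extension of $h$. Expanding it about a positive harmonic function identifies the image of the embedding of \cite{LLS}. The direction need not lie in the same space as the base point, and this is what allows $\GD\neq\GN$. Theorems A and B themselves are not used; the version we need is Lemma \ref{lem:moment}.

\subsection{Main results}

When two manifolds are compared, $\GD\cup\GN$ is identified with an open subset of each boundary. Nothing is assumed about the rest of the boundaries or about the topology. We say that they \emph{have the same data} if $\Lambda_1(f,h)=\Lambda_2(f,h)$ for all $f\in C_c^\infty(\GD)$ and $h\in C_c^\infty(\GN)$. When $r>1$, this is required only for sufficiently small $\|f\|_\infty$.

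\begin{theorem}\label{thm:iso}
Suppose that $r>0$ is not an odd integer. Let $(M_1,g_1)$ and $(M_2,g_2)$ be manifolds of dimension $n\geq2$ with Lipschitz metrics that have the same data for \eqref{eq:main}. If $\GD\cap\GN=\emptyset$, assume also that $(n-2)r\neq n+2$. Then there is an isometry $\Phi:(M_1,g_1)\to(M_2,g_2)$ that is the identity on $\GD\cup\GN$.
\end{theorem}

This is a special case of a theorem with two unknown coefficients. A \emph{medium} $(M,\sigma,\mu)$ consists of a manifold $M$, a Lipschitz symmetric positive definite contravariant $2$-tensor density $\sigma$, and a bounded measurable real density $\mu$. If $r<1$, we require $\mu\geq0$. In coordinates, $\sigma$ is a matrix and $\mu$ is a function, and they transform by
\[
\Phi^*\sigma=|\det D\Phi|\,(D\Phi)^{-1}(\sigma\circ\Phi)(D\Phi)^{-T},\qquad \Phi^*\mu=|\det D\Phi|\,\mu\circ\Phi.
\]
The associated equation is
\begin{equation}\label{eq:gen}
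\dv(\sigma\nabla u)=F(u)\,\mu,\qquad u|_{\partial M}=f,
\end{equation}
and $\Lambda(f,h)=\int_{\partial M}h\,\partial_\sigma u_f$, where $\partial_\sigma u$ is the outward flux of $\sigma\nabla u$. For $r>1$, $u_f$ denotes the small solution. Equation \eqref{eq:main} corresponds to $\sigma=g^{-1}dV_g$ and $\mu=dV_g$.

\begin{theorem}\label{thm:gauge}
Suppose that $r>0$ is not an odd integer. Let $(M_j,\sigma_j,\mu_j)$, $j=1,2$, be media of dimension $n\geq2$ with $\mu_j\neq0$ almost everywhere, and suppose that they have the same data for \eqref{eq:gen}. Then there are
\begin{itemize}
\item a $C^1$ diffeomorphism $\Phi:M_1^\circ\to M_2^\circ$ that extends continuously by the identity to $\GD\cup\GN$,
\item a constant $k>0$, and a positive solution $a$ of $\dv(\sigma_1\nabla a)=0$ with boundary values $1$ on $\GD$ and $1/k$ on $\GN$,
\end{itemize}
such that
\begin{equation}\label{eq:gauge}
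\Phi^*\sigma_2=k\,a^2\sigma_1,\qquad \Phi^*\mu_2=k\,a^{r+1}\mu_1.
\end{equation}
If $\GD\cap\GN\neq\emptyset$, then $k=1$ and $a\equiv1$.
\end{theorem}

\noindent Both theorems are proved in Section 4. For disjoint sets the factor $a$ cannot be avoided, and neither can the exception of the Yamabe exponent in Theorem \ref{thm:iso}.

Our next result shows that a single function of finitely many variables determines a smooth metric. The quantity $\Lambda(f,1)$ is the total current through the boundary, which vanishes identically for the equation $\Delta_gu=0$.

\begin{theorem}\label{thm:finite}
Suppose that $r>0$ is not an odd integer, and let $(M_1,g_1)$ be a smooth Riemannian manifold of dimension $n\geq3$. There is a finite-dimensional space $E\subset C^\infty(\partial M_1)$ with the following property. If $(M_2,g_2)$ is a smooth Riemannian manifold with the same boundary, and $\Lambda_1(f,1)=\Lambda_2(f,1)$ for all $f\in E$ (sufficiently small if $r>1$), then the two manifolds are isometric by a map that fixes the boundary.
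\end{theorem}

Non-integer powers arise naturally in the porous medium equation
\begin{equation}\label{eq:pme}
\mu\,\partial_tu=\dv(\sigma\nabla u^m),\qquad u|_{t=0}=0,\qquad u^m|_{(0,T)\times\partial M}=f\geq0 .
\end{equation}
For this equation there are no exceptional exponents.

\begin{theorem}\label{thm:pme}
Let $m>1$ and $T>0$, and consider two media of dimension $n\geq2$ with $\mu_j>0$ almost everywhere. Suppose that, for every time-independent $f\in C_c^\infty(\GD)$ with $f\geq0$, the solutions of \eqref{eq:pme} have the same flux on $(0,T)\times\GN$. Then the conclusion of Theorem \ref{thm:gauge} holds with $r=1/m$. In particular, the data for $\partial_tu=\Delta_gu^m$ on arbitrary $\GD$ and $\GN$ determine $(M,g)$ up to isometry.
\end{theorem}

\noindent Theorems \ref{thm:finite} and \ref{thm:pme} are proved in Section 5.

\vspace{.2cm}
\noindent{\bf Notations.} All functions are real-valued. A manifold is smooth, compact and connected, with nonempty boundary, and $M^\circ$ is its interior. A function $v$ is \emph{$\sigma$-harmonic} if $\dv(\sigma\nabla v)=0$. For open $\Gamma\subset\partial M$, $C_0(\Gamma)$ is the space of continuous functions on $\partial M$ that vanish outside $\Gamma$. Objects attached to $M_j$ carry the subscript $j$ or the superscript $(j)$.

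\section{A moment theorem for the boundary data}

We first isolate the expansion argument of \cite{FGL} in the form we need.

\begin{lemma}\label{lem:moment}
Suppose that $r>0$ is not an odd integer. Let $K$ be a compact metric space, let $\mathcal L\subset C(K)$ be a linear space that separates points, and let $\nu$ be a finite signed Borel measure on $K$. If
\begin{equation}\label{eq:mom}
\int_KF(1+t\ell)\,d\nu=0\qquad\text{for all }\ell\in\mathcal L,\ t\in\R,
\end{equation}
then $\nu=0$. If $r$ is not an integer, it suffices to have \eqref{eq:mom} for $|t|$ small, depending on $\ell$.
\end{lemma}

\begin{proof}
Fix $\ell\in\mathcal L$. Suppose first that $r$ is not an integer. For small $|t|$, uniform convergence gives
\[
0=\int_K(1+t\ell)^r\,d\nu=\sum_{i\geq0}\binom ri\,t^i\int_K\ell^i\,d\nu .
\]
Since every $\binom ri$ is nonzero, $\int\ell^i\,d\nu=0$ for all $i\geq0$.

Now let $r$ be an even integer. As $F$ is multiplicative, $\int F(s+\ell)\,d\nu=0$ for $s\neq0$, and then for all $s\in\R$ by continuity. In the sense of distributions, $F^{(r+1)}=2\,r!\,\delta_0$. Differentiating $r+1$ times in $s$ shows that $\ell_*\nu=0$, so again $\int\ell^i\,d\nu=0$ for all $i\geq0$.

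By polarization, $\nu$ annihilates the unital algebra generated by $\mathcal L$. This algebra is dense in $C(K)$ by the Stone--Weierstrass theorem.
\end{proof}

We shall use the following standard facts about $L=\dv(\sigma\nabla\,\cdot\,)$ with $\sigma$ Lipschitz. See \cite{GT} for the first three and \cite{AKS} for the fourth.

\begin{itemize}
\item[(E1)] For $1<s<\infty$, $L$ is an isomorphism of $W^{2,s}\cap W_0^{1,s}$ onto $L^s$. Each $f\in C(\partial M)$ has a unique $\sigma$-harmonic extension $v_f\in C(M)$, and $\min f\leq v_f\leq\max f$. If $f$ is smooth, then $v_f\in W^{2,s}(M)$.
\item[(E2)] A $\sigma$-harmonic function is locally of class $W^{2,s}$ for every $s<\infty$, and hence $C^1$. This holds up to any open part of $\partial M$ on which the function vanishes. The local norms are controlled by the $L^2$ norm on a larger set.
\item[(E3)] If $f\geq0$ and $f\not\equiv0$, then $v_f>0$ in $M^\circ$ and $\partial_\sigma v_f<0$ on $\partial M\setminus\supp f$.
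\item[(E4)] A $\sigma$-harmonic function on a connected open subset of $M^\circ$ is zero if it has zero Cauchy data on an open part of $\partial M$ adjacent to that set.
\end{itemize}

We also record a consequence of the $W^{2,s}$ estimate on the unit ball $B\subset\R^n$.

\begin{itemize}
\item[(E5)] Work in coordinates near $x\in M^\circ$, and let $P$ be a polynomial with $\sigma^{il}(x)\partial_i\partial_lP=0$. Let $w_\varepsilon$ solve $\dv(\sigma(x+\varepsilon z)\nabla w_\varepsilon)=0$ in $B$, with $w_\varepsilon=P$ on $\partial B$. Then $w_\varepsilon\to P$ in $C^1(\ol B)$ as $\varepsilon\to0$. For smooth $\sigma$ the convergence is in $C^2(\ol B)$.
\end{itemize}

Next we solve \eqref{eq:gen} for smooth $f$. By (E1), the operator $G$ defined by $L(G\phi)=\phi\mu$ and $G\phi|_{\partial M}=0$ is bounded on $L^\infty$. The equation reads $u=v_f+GF(u)$. For $r>1$ and small $\|f\|_\infty$, the contraction principle gives a unique small solution. For $r<1$ we have $\mu\geq0$. The unique solution then minimizes the strictly convex energy
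\[
\int_M\Big(\tfrac12\sigma(du,du)+\tfrac1{r+1}|u|^{r+1}\mu\Big),
\]
and it obeys the maximum principle. In both cases $\|u_f\|_\infty\leq2\|f\|_\infty$, and therefore
\begin{equation}\label{eq:close}
\|u_f-v_f\|_\infty\leq C\|f\|_\infty^r .
\end{equation}
Define
\[
D(f,h)=\int_M\sigma(dv_f,dv_h),\qquad N(f,h)=\int_MF(v_f)\,v_h\,\mu .
\]

\begin{proposition}\label{prop:exp}
Let $r\neq1$, and let $f,h$ be smooth. As $t\to0^+$ when $r>1$, and as $t\to\infty$ when $r<1$,
\[
t^{-1}\Lambda(tf,h)=D(f,h)+t^{r-1}\big(N(f,h)+o(1)\big).
\]
\end{proposition}

\begin{proof}
Since $u_f-v_f\in H_0^1$, Green's formula gives
\[
\Lambda(f,h)=\int_M\big(\sigma(du_f,dv_h)+F(u_f)v_h\mu\big)=D(f,h)+\int_MF(u_f)v_h\mu .
\]
By \eqref{eq:close}, $\|t^{-1}u_{tf}-v_f\|_\infty=O(t^{r-1})$, which tends to zero. It remains to replace $f$ by $tf$ and use the homogeneity of $F$.
\end{proof}

\section{Harmonic embeddings of a manifold with boundary}

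In this section $(M,\sigma)$ is fixed and $\Gamma\subset\partial M$ is nonempty and open. We construct a normalized version of the embedding of \cite{LLS}; see also \cite{GW}. The normalization lets it extend to the part of the boundary where all our harmonic functions vanish.

Fix $\rho\in C^\infty(M)$ that is positive in $M^\circ$ and vanishes to first order on $\partial M$. By (E2) and (E3), the function
\[
\tilde v_f=v_f/\rho
\]
extends continuously to $M\setminus\supp f$, and it is positive there if $f\geq0$ and $f\not\equiv0$.

We need a Runge theorem that allows boundary points. The proof is the classical duality argument of Lax \cite{Lax}.

\begin{lemma}\label{lem:runge}
Let $Z\subset M\setminus\ol\Gamma$ be finite. Let $u$ be $\sigma$-harmonic in a relative neighborhood $U$ of $Z$, with $u=0$ on $U\cap\partial M$. Then, on some neighborhood of $Z$, $u$ is a $C^1$ limit of functions $v_f$ with $f\in C_c^\infty(\Gamma)$.
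\end{lemma}

\begin{proof}
Let $A\subset U\setminus\ol\Gamma$ be a union of small disjoint closed coordinate balls and half-balls centered at the points of $Z$. Since $n\geq2$, the set $M^\circ\setminus A$ is connected.

Suppose that an $L^2$ density $\phi$, supported in $A$, annihilates all these $v_f$. Solve $Lw=\phi$ with $w\in H^2\cap H_0^1$. Then
\[
0=\int_Mv_f\,\phi=\int_{\partial M}f\,\partial_\sigma w,\qquad f\in C_c^\infty(\Gamma).
\]
Thus $w$ has zero Cauchy data on $\Gamma$, and $w=0$ on $M^\circ\setminus A$ by (E4). Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $A$. Then $\chi u\in H^2\cap H_0^1$ and $L(\chi u)=0$ near $A$, so
\[
\int_Mu\,\phi=\int_M\chi u\,Lw=\int_Mw\,L(\chi u)=0 .
\]
By the Hahn--Banach theorem, $u$ is a limit of functions $v_f$ in $L^2(A)$. Now apply (E2).
\end{proof}

\begin{lemma}\label{lem:jets}
The following linear maps on $C_c^\infty(\Gamma)$ are onto:
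\begin{itemize}
\item[(a)] $f\mapsto(\tilde v_f(x),\tilde v_f(y))\in\R^2$, for distinct $x,y\in M\setminus\ol\Gamma$;
\item[(b)] $f\mapsto(v_f(x),dv_f(x))\in\R\oplus T_x^*M$, for $x\in M^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to show that the ranges are dense. For (a), take a nonzero $f'\geq0$ in $C_c^\infty(\Gamma)$. Apply Lemma \ref{lem:runge} to the function that equals $v_{f'}$ near one point and $0$ near the other. For (b), constants are $\sigma$-harmonic, and (E5) with linear $P$ gives local solutions whose differentials span $T_x^*M$. Apply Lemma \ref{lem:runge} to these functions.
\end{proof}

Choose $f_0\in C_0(\Gamma)$ with $f_0>0$ on $\Gamma$. Let $K$ be the set of linear functionals $\xi$ on $C_c^\infty(\Gamma)$ with $|\xi(f)|\leq\sup_\Gamma|f/f_0|$. It is compact and metrizable in the topology of pointwise convergence, and it depends only on $\Gamma$ and $f_0$. By the maximum principle, the formula
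\[
\Psi(x)(f)=\frac{\tilde v_f(x)}{\tilde v_{f_0}(x)}
\]
defines a continuous map $\Psi:M\setminus\ol\Gamma\to K$. Let $S$ be the closure of $\Psi(M^\circ)$ in $K$.

\begin{proposition}\label{prop:emb}
The map $\Psi$ is a homeomorphism of $M\setminus\ol\Gamma$ onto a relatively open subset of $S$.
\end{proposition}

\begin{proof}
We claim that $\Psi(z_i)\to\Psi(y)$ implies $z_i\to y$, for $z_i,y\in M\setminus\ol\Gamma$. Otherwise a subsequence converges to some $z\in M$ with $z\neq y$. Choose a nonempty open set $\Gamma'\subset\Gamma$ with $z\notin\ol{\Gamma'}$, and a nonzero $f'\geq0$ in $C_c^\infty(\Gamma')$. For every $f\in C_c^\infty(\Gamma')$,
\[
\frac{\tilde v_f(z)}{\tilde v_{f'}(z)}=\lim_i\frac{\Psi(z_i)(f)}{\Psi(z_i)(f')}=\frac{\tilde v_f(y)}{\tilde v_{f'}(y)} .
\]
This contradicts Lemma \ref{lem:jets}(a) for $\Gamma'$, and the claim follows.

In particular, $\Psi$ is injective. Let $V\subset M\setminus\ol\Gamma$ be a compact neighborhood of $y$. By the claim, $\Psi(y)$ has an open neighborhood $O$ in $K$ with $\Psi^{-1}(O)\subset V$. Then $O\cap S\subset\ol{\Psi(V)}=\Psi(V)$. Hence $\Psi$ is an open map into $S$.
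\end{proof}

\section{Uniqueness for semilinear equations}

We now compare two media, with $r$ not an odd integer. In view of Proposition \ref{prop:exp}, we may work under the following hypothesis.

\begin{itemize}
\item[$(\mathcal H)$:] We have $D_1(f,h)=D_2(f,h)$ and $N_1(f,h)=N_2(f,h)$ for all $f\in C_c^\infty(\GD)$ and $h\in C_c^\infty(\GN)$. If $r$ is not an integer, this is assumed only for $f\geq0$.
\end{itemize}

By linearity, the identity for $D$ then holds for all $f\in C_c^\infty(\GD)$. By uniform approximation, the identity for $N$ extends to $f\in C_0(\GD)$, again with $f\geq0$ if $r$ is not an integer.

Let $\Gamma\subset\GD$ be nonempty and open, choose $f_0$ as in Section 3, and let $\Psi_1,\Psi_2$ be the resulting maps into the same space $K$.

\begin{proposition}\label{prop:push}
Under $(\mathcal H)$, for every $h\in C_c^\infty(\GN)$,
\begin{equation}\label{eq:push}
(\Psi_1)_*\Big(\big(v^{(1)}_{f_0}\big)^rv^{(1)}_h\mu_1\Big)=(\Psi_2)_*\Big(\big(v^{(2)}_{f_0}\big)^rv^{(2)}_h\mu_2\Big).
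\end{equation}
\end{proposition}

\begin{proof}
Denote the two measures by $\nu_1$ and $\nu_2$. For $f\in C_c^\infty(\Gamma)$,
\[
N_j(f_0+tf,h)=\int_KF\big(1+t\,\xi(f)\big)\,d\nu_j(\xi),
\]
and $f_0+tf\geq0$ for small $|t|$. The functions $\xi\mapsto\xi(f)$ separate the points of $K$. So Lemma \ref{lem:moment} applies to $\nu_1-\nu_2$.
\end{proof}

Since $\Psi$ is injective and $v_h>0$ for nonzero $h\geq0$, we already obtain an extension of the uniqueness results of \cite{LLST} to arbitrary geometries. It needs no assumption on the zero set of $\mu$.

\begin{corollary}
Suppose that $r>0$ is not an odd integer. If $(M,\sigma,\mu_1)$ and $(M,\sigma,\mu_2)$ have the same data, then $\mu_1=\mu_2$.
\end{corollary}

From now on, $\mu_j\neq0$ almost everywhere.

\begin{proposition}\label{prop:image}
Assume $(\mathcal H)$ and take $\Gamma=\GD$. Then $\Psi_1(M_1^\circ)=\Psi_2(M_2^\circ)$.
\end{proposition}

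\begin{proof}
Use \eqref{eq:push} with a nonzero $h\geq0$. Since $\Psi_j$ is a topological embedding, the total variation of $\nu_j$ is the pushforward of $(v_{f_0}^{(j)})^rv_h^{(j)}|\mu_j|$. Its support is therefore $S_j$, and so $S_1=S_2$. This holds for every choice of $\Gamma\subset\GD$ and $f_0$.

Let $x\in M_1^\circ$. There are points $y_i\in M_2^\circ$ with $\Psi_2(y_i)\to\Psi_1(x)$, and we may assume that $y_i\to y\in M_2$. We show that $y$ is an interior point.

Choose a nonzero $f_0'\geq0$ in $C_c^\infty(\GD)$ with $y\notin\supp f_0'$. Let $\Psi_j'$ and $S_j'$ be constructed from $f_0'$ and $\Gamma'=\{f_0'>0\}$. For $f\in C_c^\infty(\Gamma')$ we have
\[
\Psi_2'(y)(f)=\lim_i\frac{\Psi_2(y_i)(f)}{\Psi_2(y_i)(f_0')}=\frac{\Psi_1(x)(f)}{\Psi_1(x)(f_0')}=\Psi_1'(x)(f).
\]
By Proposition \ref{prop:emb}, $\Psi_1'$ and $\Psi_2'$ are open embeddings into the same space $S_1'=S_2'$. Hence $(\Psi_2')^{-1}\circ\Psi_1'$ maps a neighborhood of $x$ homeomorphically onto a neighborhood of $y$ in $M_2$, and it sends $x$ to $y$. By the topological invariance of the boundary, $y\in M_2^\circ$.

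It follows that $\Psi_1(x)=\Psi_2(y)\in\Psi_2(M_2^\circ)$. The reverse inclusion follows by symmetry.
\end{proof}

The next proposition converts a correspondence between harmonic functions into a correspondence between conductivities. For smooth metrics and $a\equiv1$, this step is carried out in \cite{LLS}.

\begin{proposition}\label{prop:inter}
Let $\Gamma$ be a nonempty open subset of both boundaries, let $\Phi:M_1^\circ\to M_2^\circ$ be a homeomorphism, and let $a>0$ be continuous on $M_1^\circ$. Suppose that
\begin{equation}\label{eq:inter}
v_f^{(1)}=a\cdot\big(v_f^{(2)}\circ\Phi\big)\qquad\text{for all }f\in C_c^\infty(\Gamma).
\end{equation}
Then the following hold.
\begin{itemize}
\item[(i)] $\Phi$ is a $C^1$ diffeomorphism, $a$ is $\sigma_1$-harmonic, and $\Phi^*\sigma_2=k\,a^2\sigma_1$ for a constant $k>0$.
\item[(ii)] $\Phi$ and $\Phi^{-1}$ extend continuously by the identity to $\Gamma$, and $a$ has boundary value $1$ on $\Gamma$.
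\end{itemize}
\end{proposition}

\begin{proof}
(i) By Lemma \ref{lem:jets}(b), near any point of $M_2^\circ$ there is a chart whose components are quotients $v_f^{(2)}/v_{f'}^{(2)}$. In this chart the components of $\Phi$ are $v_f^{(1)}/v_{f'}^{(1)}$, so $\Phi$ is $C^1$. By symmetry, so is $\Phi^{-1}$. The same formulas, with (E2) and \eqref{eq:inter}, now show that $\Phi$, $\Phi^{-1}$ and $a$ belong to $W^{2,s}_{\rm loc}$ for every $s<\infty$.

Let $w$ be $\sigma_2$-harmonic on an open subset of $M_2^\circ$, and put $\hat w=w\circ\Phi$. By Lemma \ref{lem:runge} and \eqref{eq:inter}, $a\hat w$ is locally a $C^1$ limit of $\sigma_1$-harmonic functions, so it is $\sigma_1$-harmonic. Taking $w=1$ shows that $a$ is $\sigma_1$-harmonic. Therefore
\[
\dv(a^2\sigma_1\nabla\hat w)=\dv\big(a\,\sigma_1\nabla(a\hat w)-a\hat w\,\sigma_1\nabla a\big)=0 .
\]
Put $\beta=(\Phi^{-1})^*(a^2\sigma_1)$, which is continuous and lies in $W^{1,s}_{\rm loc}$. We have shown that every local $\sigma_2$-harmonic function is also $\beta$-harmonic.

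Fix $y\in M_2^\circ$ and a quadratic polynomial $P$ with $\sigma_2^{il}(y)\partial_i\partial_lP=0$. The functions $w_\varepsilon$ of (E5) also solve $\dv(\beta(y+\varepsilon z)\nabla w_\varepsilon)=0$. Passing to the limit in the weak formulation gives $\beta^{il}(y)\partial_i\partial_lP=0$. Hence $\beta=b\,\sigma_2$ for a positive function $b\in W^{1,s}_{\rm loc}$.

For every local $\sigma_2$-harmonic $w$ we now have
\[
0=\dv(b\,\sigma_2\nabla w)=\sigma_2(db,dw)\qquad\text{almost everywhere}.
\]
Near each point there are $n$ such functions with independent differentials. So $db=0$, and (i) holds with $k=1/b$.

(ii) Suppose that $x_i\in M_1^\circ$ tends to $y\in\Gamma$, while $\Phi(x_i)$ tends to $z\in M_2$ with $z\neq y$. Choose nonzero $f,f'\geq0$ in $C_c^\infty(\Gamma)$, both vanishing near $z$, with $f(y)>0=f'(y)$. Then
\[
0=\lim_i\frac{v_{f'}^{(1)}(x_i)}{v_f^{(1)}(x_i)}=\lim_i\frac{v_{f'}^{(2)}(\Phi(x_i))}{v_f^{(2)}(\Phi(x_i))}=\frac{\tilde v_{f'}^{(2)}(z)}{\tilde v_f^{(2)}(z)}>0,
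\]
a contradiction. Thus $x_i\to y$ implies $\Phi(x_i)\to y$, and then $a(x_i)\to1$ by \eqref{eq:inter}. The same argument applies to $\Phi^{-1}$.
\end{proof}

We can now prove the central statement.

\begin{theorem}\label{thm:core}
Suppose that $r>0$ is not an odd integer and that $\mu_j\neq0$ almost everywhere. Then $(\mathcal H)$ implies the conclusion of Theorem \ref{thm:gauge}.
\end{theorem}

\begin{proof}
Take $\Gamma=\GD$. By Propositions \ref{prop:emb} and \ref{prop:image}, $\Phi=\Psi_2^{-1}\circ\Psi_1$ is a homeomorphism of $M_1^\circ$ onto $M_2^\circ$. It satisfies \eqref{eq:inter} with $a=v_{f_0}^{(1)}/(v_{f_0}^{(2)}\circ\Phi)$. Proposition \ref{prop:inter} gives $\Phi^*\sigma_2=ka^2\sigma_1$, where $a$ is $\sigma_1$-harmonic and equals $1$ on $\GD$.

Since $\Psi_1=\Psi_2\circ\Phi$ is an embedding, \eqref{eq:push} becomes
\begin{equation}\label{eq:dens}
a^r\,v_h^{(1)}\mu_1=\big(v_h^{(2)}\circ\Phi\big)\,\Phi^*\mu_2,\qquad h\in C_c^\infty(\GN).
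\end{equation}
Fix a nonzero $h_0\geq0$ in $C_c^\infty(\GN)$ and put $a'=v_{h_0}^{(1)}/(v_{h_0}^{(2)}\circ\Phi)$. Taking $h=h_0$ gives $\Phi^*\mu_2=a^ra'\mu_1$. As $\mu_1\neq0$ almost everywhere, \eqref{eq:dens} then yields
\[
v_h^{(1)}=a'\cdot\big(v_h^{(2)}\circ\Phi\big),\qquad h\in C_c^\infty(\GN).
\]
So Proposition \ref{prop:inter} applies to $\GN$ and $a'$ as well. Comparing the two formulas for $\Phi^*\sigma_2$, we find $a=\kappa a'$ for a constant $\kappa>0$. Thus $\Phi$ and $\Phi^{-1}$ extend by the identity to $\GN$, and
\[
a=\kappa\ \text{ on }\GN,\qquad \Phi^*\mu_2=\kappa^{-1}a^{r+1}\mu_1 .
\]

It remains to use the equality $D_1=D_2$. Let $f\in C_c^\infty(\GD)$ and $h\in C_c^\infty(\GN)$. Extend $h$ to a smooth function $H$ on $M_2$ with compact support in $M_2^\circ\cup\GN$. Then $\hat H=H\circ\Phi$ is continuous, has compact support in $M_1^\circ\cup\GN$, and has boundary values $h$. It lies in $H^1(M_1)$, because $\Phi^*\sigma_2=ka^2\sigma_1$ and $a$ is bounded below on its support. By (E2), $a$ is of class $W^{2,s}$ up to $\GN$.

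Write $v=v_f^{(1)}$. The field $\sigma_1(a\nabla v-v\nabla a)$ is divergence free, so
\begin{align}
D_2(f,h)&=\int_{M_2}\sigma_2\big(dv_f^{(2)},dH\big)=k\int_{M_1}\sigma_1\big(a\,dv-v\,da,\,d\hat H\big)\nonumber\\
&=k\kappa\,D_1(f,h)-k\int_{\GN}fh\,\partial_{\sigma_1}a .\label{eq:lin}
\end{align}
Choose nonzero $f,h\geq0$ with disjoint supports. Then $D_1(f,h)<0$ by (E3), and the last integral vanishes. Hence $k\kappa=1$, which proves \eqref{eq:gauge}.

Finally, suppose that $\GD\cap\GN\neq\emptyset$. There $a$ equals both $1$ and $\kappa$, so $\kappa=k=1$. Now \eqref{eq:lin} shows that $\partial_{\sigma_1}a=0$ on $\GD\cap\GN$. Applying (E4) to $a-1$ gives $a\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
Proposition \ref{prop:exp} gives $(\mathcal H)$, so Theorem \ref{thm:core} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
With $\sigma_j=g_j^{-1}dV_{g_j}$ and $\mu_j=dV_{g_j}$, dividing the two identities in \eqref{eq:gauge} gives $\Phi^*g_2=a^{r-1}g_1$. Comparing volume densities, we obtain
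\[
a^{n(r-1)/2}=k\,a^{r+1}.
\]
If $(n-2)r\neq n+2$, the two exponents differ. Then $a$ is constant, and so $a\equiv1$. If $\GD\cap\GN\neq\emptyset$, we already know that $a\equiv1$. In either case $\Phi$ is an isometry of the interiors, and it extends to their metric completions $M_1$ and $M_2$.
\end{proof}

The exceptions for disjoint sets are genuine, by the mechanism found in \cite{DKN}. Suppose that $\GD\cap\GN=\emptyset$, and let $a\in C^1(M)$ be positive and $\sigma$-harmonic, with $a=1$ on $\GD$ and $a=1/k$ on $\GN$. If $u$ solves \eqref{eq:gen}, then $u/a$ solves the equation for the medium $(M,ka^2\sigma,ka^{r+1}\mu)$. It has the same Dirichlet data. Since $u=0$ on $\GN$, it also has the same flux there.

In particular, let $n\geq3$, and let $a$ be harmonic on $(M,g)$ with $a\geq1$, $a\not\equiv1$, and $a=1$ on $\GD\cup\GN$. Such a function exists whenever $\GD\cup\GN$ is not dense in $\partial M$. The metrics $g$ and $a^{4/(n-2)}g$ have different volumes. Yet they have the same data for $\Delta_gu=0$, and also for \eqref{eq:main} with $r=(n+2)/(n-2)$.

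Our method says nothing about $r=3,5,7,\dots$. For these values $F$ is a polynomial, and Lemma \ref{lem:moment} fails. We conjecture that Theorem \ref{thm:iso} remains true for them.

\section{Finite-dimensional data and the porous medium equation}

We close with two further applications of Lemma \ref{lem:moment}. In the first, the map between the manifolds is not known in advance to be injective. It turns out to be a harmonic morphism in the sense of \cite{Fu}.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Attach a collar to $M_1$, so that it lies in the interior of a smooth Riemannian manifold $\widetilde M$. By (E5), at each point of $M_1$ the $2$-jets of local harmonic functions fill the hyperplane of jets annihilated by $\Delta_{g_1}$. Apply Lemma \ref{lem:runge} on $\widetilde M$ with $\Gamma=\partial\widetilde M$; for smooth coefficients the approximation holds in $C^2$. It shows that harmonic functions on $\widetilde M$ realize all these jets and separate the points of $M_1$.

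By compactness, there are harmonic functions $v_1,\dots,v_d$ on $\widetilde M$ such that
\begin{itemize}
\item $\Psi_1=(v_1,\dots,v_d)$ embeds a neighborhood of $M_1$ into $\R^d$;
\item at every point of $M_1$, the $2$-jets of $1,v_1,\dots,v_d$ span that hyperplane.
\end{itemize}
Put $f_i=v_i|_{\partial M_1}$ and $E=\operatorname{span}\{1,f_1,\dots,f_d\}$.

Let $(M_2,g_2)$ be as in the statement, and put $\Psi_2=(v_{f_1}^{(2)},\dots,v_{f_d}^{(2)})$. By Proposition \ref{prop:exp}, $N_1(f,1)=N_2(f,1)$ for $f\in E$. Lemma \ref{lem:moment}, applied to the linear forms on a large ball in $\R^d$, gives
\[
(\Psi_1)_*dV_{g_1}=(\Psi_2)_*dV_{g_2}.
\]
Thus the volumes of $M_1$ and $M_2$ agree. Taking supports, we also get $\Psi_2(M_2)=\Psi_1(M_1)$. The map $\pi=\Psi_1^{-1}\circ\Psi_2:M_2\to M_1$ is smooth, and it is the identity on the boundary.

For $y\in M_2$, the functional $\phi\mapsto\Delta_{g_2}(\phi\circ\pi)(y)$ depends only on the $2$-jet of $\phi$ at $\pi(y)$. It annihilates $1,v_1,\dots,v_d$. Hence there is a function $\lambda$ with
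\begin{equation}\label{eq:morph}
\Delta_{g_2}(\phi\circ\pi)=\lambda\,(\Delta_{g_1}\phi)\circ\pi\qquad\text{for all smooth }\phi .
\end{equation}
The second order terms give $D\pi\,g_2^{-1}D\pi^{T}=\lambda g_1^{-1}$. So $\lambda$ is continuous, nonnegative, and not identically zero. On $\{\lambda>0\}$, the map $\pi$ is locally a diffeomorphism with $\pi^*g_1=\lambda g_2$. There \eqref{eq:morph} says that $\Delta_{g_2}=\lambda\Delta_{\lambda g_2}$, that is, $(n-2)\,d\lambda=0$. By continuity and connectedness, $\lambda$ is a positive constant on $M_2$.

Consequently $\pi$ has invertible differential everywhere, and it maps interior points to interior points. Being the identity on the boundary, it is a covering map with one sheet. The equality of the volumes gives $\lambda=1$, so $\pi$ is an isometry.
\end{proof}

We turn to \eqref{eq:pme}, and put $r=1/m\in(0,1)$. A \emph{weak solution} is a bounded $u\geq0$ with $u^m-v_f\in L^2(0,T;H_0^1)$ such that
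\begin{equation}\label{eq:weak}
\int_0^T\!\!\int_M\big(\sigma(du^m,d\eta)-u\,\partial_t\eta\,\mu\big)\,dt
\end{equation}
vanishes for all $\eta\in H^1((0,T)\times M)$ that vanish at $t=T$ and on $(0,T)\times\partial M$. If $\eta$ vanishes only at $t=T$, then \eqref{eq:weak} is, by definition, the boundary flux tested against $\eta$.

The proof of the next lemma uses standard methods (see \cite{Va}). We include it because we need the estimate.

\begin{lemma}\label{lem:pme}
Let $\mu>0$ almost everywhere, and let $f\geq0$ be smooth. Then \eqref{eq:pme} has a unique weak solution. It satisfies $0\leq u^m\leq v_f$ and
\begin{equation}\label{eq:en}
\int_0^T\!\!\int_M\sigma\big(d(v_f-u^m),d(v_f-u^m)\big)\,dt\leq\|f\|_\infty^{1+r}\int_M\mu .
\end{equation}
\end{lemma}

\begin{proof}
Divide $(0,T)$ into intervals of length $\tau$. Put $U_0=0$, and define $U_i\in v_f+H_0^1$ by
\[
\tau\,LU_i=\big(F(U_i)-F(U_{i-1})\big)\mu,
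\]
which is solved by convex minimization. By the comparison principle, the map $U_{i-1}\mapsto U_i$ preserves order and $U_1\geq0$. This map also fixes $v_f$. Hence $0\leq U_{i-1}\leq U_i\leq v_f$. Testing with $v_f-U_i$ gives
\[
\tau\int_M\sigma\big(d(v_f-U_i),d(v_f-U_i)\big)\leq\|f\|_\infty\int_M(U_i^r-U_{i-1}^r)\,\mu .
\]
The right side telescopes when we sum over $i$. So the associated step functions in $t$ satisfy the bound in \eqref{eq:en}. They are also uniformly bounded and increasing in $t$, and hence bounded in $BV((0,T)\times M)$. As $\tau\to0$, a subsequence converges almost everywhere, and weakly in $L^2(0,T;H^1)$, to a function $U$. Then $u=U^r$ is a weak solution with the stated bounds.

If $u_1$ and $u_2$ are weak solutions, test their difference with $\eta=\int_t^T(u_1^m-u_2^m)\,ds$. This gives
\[
\frac12\int_M\sigma\big(d\eta(0),d\eta(0)\big)+\int_0^T\!\!\int_M(u_1-u_2)(u_1^m-u_2^m)\,\mu\,dt=0,
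\]
and so $u_1=u_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pme}]
Let $f\in C_c^\infty(\GD)$ with $f\geq0$, and let $h\in C_c^\infty(\GN)$. For $\lambda>0$, let $u_\lambda$ be the solution with boundary data $\lambda f$, and let $J(\lambda)$ be its flux tested against $(T-t)h$. Taking $\eta=(T-t)v_h$ in \eqref{eq:weak}, we find
\[
J(\lambda)=\frac{T^2}2\,\lambda\,D(f,h)+\int_0^T\!\!\int_Mu_\lambda\,v_h\,\mu\,dt .
\]
By Lemma \ref{lem:pme}, $0\leq\lambda^{-1}u_\lambda^m\leq v_f$ and
\[
\|\lambda^{-1}u_\lambda^m-v_f\|^2_{L^2(0,T;H_0^1)}=O(\lambda^{r-1}).
\]
Hence $\lambda^{-r}u_\lambda\to v_f^{\,r}$ in $L^1$ as $\lambda\to\infty$, and
\[
\lambda^{-1}J(\lambda)=\frac{T^2}2\,D(f,h)+\lambda^{r-1}\big(T\,N(f,h)+o(1)\big).
\]
Since $r$ is not an integer, the equality of the fluxes gives $(\mathcal H)$, and Theorem \ref{thm:core} applies. Finally, $r<1$ implies $(n-2)r\neq n+2$. So the last assertion follows as in the proof of Theorem \ref{thm:iso}.
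\end{proof}

\end{document}
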